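\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[1]{label=\upshape(\roman*)}
\newcommand\N{\mathbb N}
\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}
\newcommand\dist{\operatorname{dist}}
\newcommand\diam{\operatorname{diam}}
\newcommand\cC{\mathcal C}
\newcommand\cF{\mathcal F}
\newcommand\cI{\mathcal I}
\newcommand\cL{\mathcal L}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Geodesic visual metrics for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every one-ended hyperbolic group has a Cayley graph whose boundary carries a geodesic visual metric. The Hausdorff dimension of this metric can be taken arbitrarily close to the infimum of the dimensions of all visual metrics for the group.
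\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A hyperbolic group acts on many geodesic spaces, and each action puts its own metrics on the boundary of the group. It is a basic problem to decide how good these metrics can be if one is free to choose the action. In this paper we ask whether distances in the boundary can be realized by curves.

Let a hyperbolic group $G$ act \emph{geometrically} (isometrically, properly, and cocompactly) on a proper geodesic space $Y$. A metric $\rho$ on $\partial Y=\partial G$ is \emph{visual} with parameter $\eps>0$ if
\[
C^{-1}e^{-\eps(x|y)}\le\rho(x,y)\le Ce^{-\eps(x|y)}
\]
for some $C$ and all $x,y\in\partial Y$, where $(x|y)$ is the Gromov product in $Y$. The metric is \emph{geodesic} if any two points $x,y$ are joined by a curve of length $\rho(x,y)$.

Visual metrics exist for all small $\eps$. Bonk and Foertsch \cite{BF} showed that the supremum $\eps_0$ of the possible parameters determines the asymptotic upper curvature of $Y$, which equals $-\eps_0^2$. A visual metric with parameter $\eps<\eps_0$ is a snowflake, and has no non-constant rectifiable curves. So a geodesic visual metric can only occur at the critical parameter $\eps_0$, where the general theory provides no metric at all.

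The model examples of geodesic visual metrics come from rank one symmetric spaces and from hyperbolic buildings \cite{Bou}. Kinneberg \cite{Kin} obtained such metrics for groups with sphere boundary, assuming that the growth rate is extremal for the curvature bound. For a general one-ended group, $\partial G$ is connected, locally connected, and has no cut points \cite{BeM,Bow99,Sw}. Bonk and Kleiner \cite{BK} proved that it is linearly connected and contains quasi-arcs, but these arcs need not be rectifiable. Stark's survey \cite[Section 5]{St} describes this state of affairs and gives an example of a visual metric without any geodesics.

This leaves the question of which hyperbolic groups admit a geodesic visual metric. We have not seen it stated as a formal conjecture, and we know of earlier answers only for special classes such as those above. Our main result answers it in general.

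\begin{theorem}\label{main}
An infinite hyperbolic group is one-ended if and only if it has a finite generating set such that the boundary of the corresponding Cayley graph carries a geodesic visual metric.
\end{theorem}

One implication is clear, because the boundary is connected only if the group is one-ended. For the other we prove a more precise statement.

\begin{theorem}\label{holder}
Let a one-ended hyperbolic group $G$ act geometrically on a proper geodesic space $Y$. Let $\sigma_Y$ be a visual metric on $\partial Y$, and let $0<\alpha<1$. Then the boundary of some Cayley graph of $G$ carries a geodesic visual metric $\rho$ with $\rho\le C\sigma_Y^\alpha$ for some constant $C$. In particular,
\[
\dim_H(\partial G,\rho)\le\alpha^{-1}\dim_H(\partial G,\sigma_Y).
\]
\end{theorem}

So the infimum of the dimensions of visual metrics does not change if we only allow geodesic ones coming from word metrics. Inside the group the theorem has the following consequence.

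\begin{cor}\label{rank}
Every one-ended hyperbolic group $G$ has a word metric $d_S$ and constants $\eps,C>0$ with the following properties. The space $(G,\eps d_S)$ has a visual metric with parameter $1$. Moreover, for every bi-infinite geodesic $\omega$ there is a map $f$ from a closed half-plane in $\mathbb H^2$ into $(G,\eps d_S)$ that changes all distances by at most $C$, and that takes the boundary line to within Hausdorff distance $C$ of $\omega$.
\end{cor}

In other words, there is an asymptotic upper curvature bound $-1$, and it is achieved along every geodesic. For closed Riemannian manifolds, the corresponding hyperbolic rank condition forces local symmetry by a theorem of Hamenst\"adt \cite{Ha}. Its coarse version can be arranged for every one-ended hyperbolic group.

We now outline the proof. Rescale a metric on $G$ so that its critical parameter is $1$. Chains that violate the triangle inequality for parameters slightly larger than $1$ converge, after translation, to a curve of finite length. Suppose this curve has a point whose ray comes close to all geodesic words of a certain length. Then translates of the curve nearly join any two points, and the remaining gaps can be filled by iteration. The same argument shows that the critical parameter is attained (Proposition~\ref{criterion}).

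The curve may, however, lie in the nowhere dense set $F$ of points whose rays omit one of these words. We exclude this by changing the metric. We construct a continuum $\Gamma\subset\partial G$ such that no continuum in $F$ can be assembled from the words that occur in rays to $\Gamma$. Then we shorten the metric after every word that does not occur. This makes all continua in $F$ long, and leaves $\Gamma$ unaffected.

The main difficulty is the symmetry of a metric. If a word is not shortened, then neither is its inverse, and the inverse words might form unwanted continua. We prevent this by making $\Gamma$ avoid obstacles that depend on the direction from which a ray arrives (Proposition~\ref{generic}).

Several devices in the proof are known. Lemma~\ref{curve} is a form of the line-fitting characterization of snowflakes, due to Laakso and Tyson--Wu \cite{TW}. Iterated gap filling appears in \cite{BeM,BK}. Obstacles are avoided one scale at a time in \cite{MS}, and for points on an arc in \cite[Section 3]{BoM}. The counting function in Section~\ref{s:metric} is modeled on that of Epstein and Fujiwara \cite{EF}. The approximation by word metrics in Lemma~\ref{word} is due to Oreg\'on-Reyes \cite{OR}. We include proofs of the versions that we need.

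Section~\ref{s:aux} collects facts on boundaries and introduces length functions. The criterion for a geodesic metric is proved in Section~\ref{s:crit}. Section~\ref{s:thin} contains the topological preparation for the construction of $\Gamma$, which is carried out in Section~\ref{s:gen}. The results stated above are proved in Section~\ref{s:metric}, and Section~\ref{s:rem} lists some questions.

\subsection{Notation}
We write $a\lesssim b$ if $a\le Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$. The constants here and in $O(1)$ never depend on the points, group elements, or scales under consideration. Open and closed balls are denoted by $B(x,\varrho)$ and $\overline B(x,\varrho)$. A \emph{continuum} is a compact connected set with more than one point.

\section{Auxiliary facts}\label{s:aux}

From now on $G$ is a one-ended hyperbolic group with a word metric $d$. We put $|g|=d(1,g)$, $X=\partial G$, and $\overline G=G\cup X$. Gromov products are based at $1$. We fix a visual metric $\sigma$ on $X$ with parameter $\eps$, and metric notions in $X$ refer to $\sigma$ unless we say otherwise.

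Geodesics in $G$ are sequences of vertices, indexed by intervals of integers. Finite ones are \emph{segments} and bi-infinite ones are \emph{lines}. A \emph{ray} always starts at $1$. We use thinness of triangles and the Morse lemma without comment (see \cite[Chapter III.H]{BH}).

The space $X$ is a locally connected continuum without cut points \cite{BeM,Bow99,Sw}. In particular, its connected open subsets are arcwise connected. The action of $G$ on $X$ is minimal, and the pairs $(g^+,g^-)$ of fixed points of elements of infinite order are dense in $X\times X$ \cite[8.2]{Gr}.

We fix $D$ such that for all rays $r,r'$ to points $x,x'\in X$,
\begin{equation}\label{fellow}
\sigma(x,x')\le e^{-\eps n}\quad\Longrightarrow\quad d(r(i),r'(i))\le D\ \text{ for }0\le i\le n.
\end{equation}
If $E$ is a continuum, $x\in E$, and $0<\varrho\le\frac12\diam E$, then the component of $E\cap\overline B(x,\varrho)$ containing $x$ has a point at distance $\varrho$ from $x$. We denote this continuum by $E(x,\varrho)$.

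\begin{definition}
A \emph{length function} is a symmetric, left-invariant function $\psi\colon G\times G\to\R$ with the following properties:
\begin{enumerate}
\item $ad-C\le\psi\le bd+C$ for some $a,b,C>0$.
\item For every $A$, the quantity $|\psi(g,g')-\psi(g,h)-\psi(h,g')|$ is uniformly bounded over all triples in which $h$ is within distance $A$ of a segment from $g$ to $g'$.
\end{enumerate}
\end{definition}

Word metrics are length functions, and so are the distances between orbit points for a geometric action. Condition (ii), applied at the center of a triangle, gives the triangle inequality for $\psi$ up to an additive constant.

For $x\ne y$ in $X$ choose a center $\mu(x,y)=\mu(y,x)\in G$ of the triangle with vertices $1,x,y$. It lies within $O(1)$ of $r(n)$, where $r$ is a ray to $x$ and $n=\lfloor(x|y)\rfloor$. We define
\[
q_\psi(x,y)=e^{-\psi(1,\mu(x,y))},\qquad q_\psi(x,x)=0.
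\]
Then $q_\psi(x,z)\lesssim\max\{q_\psi(x,y),q_\psi(y,z)\}$ and $\sigma^{b/\eps}\lesssim q_\psi\lesssim\sigma^{a/\eps}$. If $\psi$ comes from a geometric action, then the visual metrics with parameter $s$ for this action are exactly the metrics comparable to $q_\psi^s$. In particular, $\sigma\asymp q_{\eps d}$.

Suppose that $h\in G$ and $p,p'\in X$ satisfy $(h^{-1}|p),(h^{-1}|p')\le A$. Then $\mu(hp,hp')$ is at bounded distance from $h\mu(p,p')$, and a segment from $1$ to this point passes near $h$. Hence
\begin{equation}\label{scale}
q_\psi(hp,hp')\asymp e^{-\psi(1,h)}q_\psi(p,p'),
\end{equation}
with constants depending on $A$ and $\psi$. Note that $(h^{-1}|h^{-1}x)$ is, up to $O(1)$, the distance from $h$ to a ray to $x$. We record three consequences.

First, every element of $G$ is bi-Lipschitz for $q_\psi$. Second, if $h=\mu(x,y)$ and $p,p'\in\overline B(x,A\sigma(x,y))$, then
\begin{equation}\label{local}
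q_\psi(p,p')\asymp q_\psi(x,y)\,q_\psi(h^{-1}p,h^{-1}p').
\end{equation}
Third, let $r$ be a ray to $x$, and let $d(h,r(n))\le A$. Then $h^{-1}$ multiplies distances in $\overline B(x,e^{-\eps n})$ by $e^{\eps n}$, up to a bounded factor. The image of this ball contains a ball of definite radius around $h^{-1}x$. So for every $T\subset X$,
\begin{equation}\label{dist}
\min\{1,e^{\eps n}\dist(x,T)\}\asymp\min\{1,\dist(h^{-1}x,h^{-1}T)\}.
\end{equation}

A \emph{chain} is a finite sequence $x_0,\dots,x_n$ in $X$, and its \emph{$s$-length} is $\sum_iq_\psi(x_{i-1},x_i)^s$. We call $s>0$ \emph{admissible} for $\psi$ if $q_\psi^s$ is comparable to a metric. Equivalently, the $s$-length of every chain from $x$ to $y$ is $\gtrsim q_\psi(x,y)^s$. Let $s(\psi)$ be the supremum of the admissible exponents.

\begin{lemma}\label{crit}
Let $\psi,\psi'$ be length functions, and let $v=\log\#\{g:|g|\le1\}$.
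\begin{enumerate}
\item If $s'$ is admissible for $\psi'$ and $s\psi\le s'\psi'+C$, then $s$ is admissible for $\psi$.
\item Let $\theta>0$. If $\psi(1,r(n))\ge\theta n-C$ for all $n$ and all rays $r$ to points of some continuum, then $s(\psi)\le v/\theta$.
\end{enumerate}
\end{lemma}

In particular, $0<s(\psi)<\infty$, and every $s<s(\psi)$ is admissible. Moreover, $\psi\le\lambda\psi'+C$ implies $s(\psi)\ge s(\psi')/\lambda$.

\begin{proof}
(i) Consider a chain from $x=x_0$ to $y\ne x$. Let $i$ be the first index with $\sigma(x,x_i)\ge\sigma(x,y)$. If $\sigma(x,x_i)>2\sigma(x,y)$, then $x$ and $y$ lie within $2\sigma(x_{i-1},x_i)$ of $x_{i-1}$. In this case \eqref{local} gives $q_\psi(x,y)\lesssim q_\psi(x_{i-1},x_i)$, and we are done.

Otherwise, put $y_j=\mu(x,y)^{-1}x_j$. Then $\sigma(y_0,y_i)\gtrsim1$, and by \eqref{local},
\[
\sum_{j\le i}\frac{q_\psi(x_{j-1},x_j)^s}{q_\psi(x,y)^s}
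\gtrsim\sum_{j\le i}q_{\psi'}(y_{j-1},y_j)^{s'}
\gtrsim q_{\psi'}(y_0,y_i)^{s'}\gtrsim1 .
\]

(ii) Sorting the points of the continuum by $r(n)$ covers it by at most $e^{vn}$ sets of $q_\psi$-diameter $\lesssim e^{-\theta n}$. In a metric space, the diameters of the sets in a finite cover of a continuum add up to at least its diameter. Hence $s\theta\le v$ for all admissible $s$.
\end{proof}

\begin{lemma}\label{word}
For every length function $\psi$ and every $\lambda>1$ there are a word metric $d_S$ and constants $L,C>0$ with $\psi-C\le Ld_S\le\lambda\psi+C$.
\end{lemma}

\begin{proof}
Let $S=\{g\ne1:\psi(1,g)\le L_0\}$. For large $L_0$ this is a finite symmetric generating set. The rough triangle inequality gives $\psi\le(L_0+C_1)d_S+C_1$, with $C_1$ independent of $L_0$.

Now cut a $d$-geodesic from $g$ to $h$ successively into maximal pieces with $\psi\le L_0$. After increasing $C_1$, all pieces but the last have $\psi\ge L_0-C_1$. Rough additivity then gives
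\[
(L_0-2C_1)(d_S(g,h)-1)\le\psi(g,h)+C_1 .
\]
Take $L=L_0+C_1$ with $L_0$ large.
\end{proof}

A \emph{language} is a $G$-invariant set $\cL$ of segments that is closed under passing to subsegments. An \emph{$\cL$-ray} is a ray all of whose segments belong to $\cL$. The set $\Lambda(\cL)\subset X$ of endpoints of $\cL$-rays is compact. If $r$ is an $\cL$-ray to $x$, then its translated tails are $\cL$-rays. Therefore
\begin{equation}\label{shift}
d(h,r(n))\le D\quad\Longrightarrow\quad h^{-1}x\in\bigcup_{|w|\le D}w\Lambda(\cL).
\end{equation}

\section{A criterion for geodesic metrics}\label{s:crit}

In this section we reduce the problem to a lower bound for the dimension of certain continua.

For $k\in\N$ let $\cU_k$ be the finite set of segments $u$, indexed by $[-k,k]$, that satisfy $u(0)=1$ and extend to lines. A geodesic $\beta$ \emph{visits} $u$ if there are $g\in G$ and $t$ such that both distances $d(\beta(t\pm k),gu(\pm k))$ are at most $D_1$. Here $D_1$ is a constant depending only on $d$, chosen in the next paragraph. Let $\cF_u$ be the language of segments that do not visit $u$, and put $F_u=\Lambda(\cF_u)$.

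The set $F_u$ is nowhere dense. To see this, extend $u$ to a line from $p^-$ to $p^+$. If $D_1$ is large, then every geodesic from a vertex sufficiently close to $p^-$ to the point $p^+$ visits $u$. Given a non-empty open set $O\subset X$, choose $g$ with $g^+\in O$ and $g^-$ close to $p^-$. For large $n$ we have $g^np^+\in O$, and every geodesic from $g^{-n}$ to $p^+$ visits $u$. So $g^np^+\in O\setminus F_u$.

For $E\subset X$ let $n_\psi(E,\delta)$ be the largest number of points in $E$ with mutual $q_\psi$-distance at least $\delta$. We put
\[
\dim_\psi E=\limsup_{\delta\to0}\frac{\log n_\psi(E,\delta)}{\log(1/\delta)}.
\]
This quantity is invariant under $G$.

\begin{proposition}\label{criterion}
For every $a>0$ there is $k\in\N$ with the following property. Let $\psi$ be a length function with $s(\psi)=1$ and $\psi\ge ad-C$ for some $C$. Suppose that $\dim_\psi E>1$ for all $u\in\cU_k$ and all continua $E\subset F_u$. Then $q_\psi$ is comparable to a geodesic metric.
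\end{proposition}

It is essential that $k$ does not depend on $\psi$ or $C$. The proof needs two lemmas, in which we write $q=q_\psi$.

\begin{lemma}\label{curve}
Suppose that $s_j\to1$ and that no $s_j$ is admissible. Then there is a non-constant curve $\gamma\colon[0,1]\to X$ with $q(\gamma(t),\gamma(t'))\lesssim|t-t'|$.

If $s_j=1$ for all $j$, we can also arrange the following. For every arc $J$ in the image of $\gamma$ and every open set $W\supset J$, the endpoints of $J$ are joined by chains in $W$ of arbitrarily small $1$-length.
\end{lemma}

\begin{proof}
For each $j$ consider the chains $x_0,\dots,x_n$ whose $s_j$-length $L$ satisfies $L<q(x_0,x_n)^{s_j}/j$. Choose one with $n$ minimal. Let $Lt_i$ be the $s_j$-length of $x_0,\dots,x_i$. By minimality, a proper subchain $x_i,\dots,x_{i'}$ satisfies
\[
q(x_i,x_{i'})^{s_j}\le jL(t_{i'}-t_i)\le(t_{i'}-t_i)\,q(x_0,x_n)^{s_j}.
\]
The inequality between the outer terms also holds for the whole chain. In particular, $q(x_0,x_i)\le q(x_0,x_n)$, which implies $\sigma(x_0,x_i)\lesssim\sigma(x_0,x_n)$.

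Put $y_i=\mu(x_0,x_n)^{-1}x_i$. By \eqref{local}, the chain $y_0,\dots,y_n$ has $s_j$-length $\lesssim1/j$, and
\[
q(y_0,y_n)\gtrsim1,\qquad q(y_i,y_{i'})^{s_j}\lesssim|t_i-t_{i'}|.
\]
Define $\gamma_j=y_i$ on $[t_i,t_{i+1})$ and $\gamma_j(1)=y_n$. Then
\[
q(\gamma_j(t),\gamma_j(t'))^{s_j}\lesssim|t-t'|+1/j .
\]
By the Arzel\`a--Ascoli argument, a subsequence converges uniformly to a curve $\gamma$ as in the first statement.

Now let $s_j=1$. If $\gamma$ maps a closed interval into $W$, then any two points of its image are joined by arbitrarily short chains in $W$, obtained from the $\gamma_j$. Finitely many such intervals cover $\gamma^{-1}(J)$. Their images are closed and cover the connected set $J$. So we can pass from one endpoint of $J$ to the other through finitely many of these images.
\end{proof}

\begin{lemma}\label{bridge}
There is $C_0$, depending only on $d$ and $\sigma$, such that the following holds for all $k\ge C_0$ and $\tau=C_0e^{-\eps k}$. Let $J$ be an arc with an interior point $\xi$ that lies in no set $gF_u$, where $g\in G$ and $u\in\cU_k$. Then there are $K\ge1$, a finite set $\cI$ of translates of subarcs of $J$, and open sets $W_I\supset I$ for $I\in\cI$, with this property. For all $x\ne y$ in $X$ there are $h\in G$ and $I\in\cI$ such that:
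\begin{enumerate}
\item the endpoints $x',y'$ of $hI$ satisfy $\sigma(x,x'),\sigma(y,y')\le\tau\sigma(x,y)$;
\item $q(hp,hp')\le Kq(x,y)q(p,p')$ for all $p,p'\in W_I$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $O(1)$ depends only on $d$. Let $r$ be a ray to $\xi$ and let $u\in\cU_k$. Every tail of $r$ visits $u$. Take a visit, given by $g\in G$, that occurs late compared with the Gromov products of $\xi$ with the endpoints of $J$. Then the lines from both endpoints of $J$ to $\xi$ pass within $O(1)$ of $gu(-k)$ and then of $gu(k)$.

The point $\xi_u=g^{-1}\xi$ divides $g^{-1}J$ into two arcs $I_u',I_u''$. Let $e_u',e_u''$ be their other endpoints. If a line from $p^-$ to $p^+$ extends $u$, then
\begin{equation}\label{ends}
(e_u'|p^-),\ (e_u''|p^-),\ (\xi_u|p^+)\ \ge\ k-O(1).
\end{equation}
Let $\cI$ consist of all the arcs $I_u'$ and $I_u''$.

Given $x\ne y$, take a line $\omega$ from $x$ to $y$, parametrized so that $h=\omega(0)$ is closest to $1$. Then $h$ is within $O(1)$ of $\mu(x,y)$. Let $u$ be the restriction of $h^{-1}\omega$ to $[-k,k]$. The points $p^-=h^{-1}x$ and $p^+=h^{-1}y$ have Gromov product $O(1)$ with $h^{-1}$. For large $k$ the same holds for $e_u',e_u'',\xi_u$ by \eqref{ends}. Now \eqref{scale} for $\sigma$, together with \eqref{ends}, gives (i) for both $I=I_u'$ and $I=I_u''$.

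We claim that for one of these two arcs $I$ we have $(h^{-1}|p)\le A$ for all $p\in I$, where $A$ is independent of $x$ and $y$. Otherwise, for some $u$, a sequence of such elements $h^{-1}$ would converge to a point of $I_u'\cap I_u''=\{\xi_u\}$. This contradicts $(h^{-1}|\xi_u)=O(1)$.

It follows that $(h^{-1}|p)\le A+O(1)$ on a neighborhood $W_I$ of $I$ that does not depend on $h$. So (ii) follows from \eqref{scale}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{criterion}]
Choose $k\ge C_0$ so large that $\tau\le1/2$ and $\tau^{a/(2\eps)}\le1/4$.

Let $\gamma$ be a curve as in Lemma~\ref{curve}, and let $J$ be an arc in its image. Then $\dim_\psi J\le1$. By our hypothesis, the closed sets $J\cap gF_u$ contain no subarcs. By Baire's theorem they do not cover the interior of $J$, and so Lemma~\ref{bridge} applies to $J$.

Given $x\ne y$, we call $(x,y)$ the \emph{gap} of generation $0$. The lemma replaces it with a \emph{bridge} $hI$ and two gaps $(x,x')$ and $(y',y)$ of generation $1$. We repeat this with all non-degenerate gaps. There are at most $2^i$ gaps $(p,p')$ of generation $i$. They lie in $\overline B(x,2\sigma(x,y))$ and satisfy $\sigma(p,p')\le\tau^i\sigma(x,y)$. Since $q\lesssim\sigma^{a/\eps}$, applying \eqref{local} to both $q$ and $\sigma$ gives $q(p,p')\lesssim\tau^{ia/\eps}q(x,y)$. Hence there is $K_1$ such that for all $s\in[1/2,1]$,
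\begin{equation}\label{gaps}
\sum_{(p,p')\text{ of generation }i}q(p,p')^s\le K_12^{-i}q(x,y)^s .
\end{equation}

\smallskip
\emph{Claim.} The exponent $1$ is admissible.
\smallskip

Suppose not, and take $\gamma$ from the second part of Lemma~\ref{curve}. Put $B=1/(8KK_1)$. Since elements of $G$ are bi-Lipschitz, the endpoints of each $I\in\cI$ are joined by a chain in $W_I$ of $1$-length less than $B$. There are finitely many of these chains. So their $s$-lengths are less than $B$ for some $s\in[1/2,1)$.

Given $x\ne y$, replace all bridges of the gaps of generation less than $n$ by the translates of these chains, and jump across the gaps of generation $n$. By Lemma~\ref{bridge}(ii) and \eqref{gaps}, we obtain a chain from $x$ to $y$ of $s$-length at most
\[
(2KK_1B+K_12^{-n})\,q(x,y)^s .
\]
For large $n$ this is at most $\frac12q(x,y)^s$. Applying this to every link, and repeating, produces chains from $x$ to $y$ of arbitrarily small $s$-length. So $s$ is not admissible. This contradicts $s<s(\psi)$, and the Claim follows.

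\smallskip
Let $\rho_0\asymp q$ be a metric. Now take $\gamma$ from Lemma~\ref{curve} with $s_j=1+1/j$. It is Lipschitz for $\rho_0$, so $J$ and all arcs in $\cI$ have finite $\rho_0$-length. By Lemma~\ref{bridge}(ii) and \eqref{gaps}, the bridges of all generations have total length $\lesssim\rho_0(x,y)$.

Subdivide the bridges of generation less than $n$ finely, and jump across the gaps of generation $n$. This gives chains from $x$ to $y$ with arbitrarily small links and total $\rho_0$-length $\lesssim\rho_0(x,y)$. By compactness, they subconverge to a curve with the same length bound. So the length metric induced by $\rho_0$ is comparable to $\rho_0$. It is geodesic, because $X$ is compact.
\end{proof}

\section{Thin sets}\label{s:thin}

In this section and the next we assume that $X$ is not a circle. Then every arc in $X$ is nowhere dense. Indeed, otherwise $X$ would have an open subset homeomorphic to $\R$, and would be a $1$-manifold by minimality of the action.

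A closed set $Z\subset X$ is \emph{thin} if $O\setminus Z$ is non-empty and connected for every non-empty connected open set $O$. Finite unions of thin sets are thin. A point $b$ is a \emph{local cut point} if $\{b\}$ is not thin. Our goal is to cut a nowhere dense set into small pieces by a thin set.

\begin{proposition}\label{wall}
Let $F\subset X$ be closed and nowhere dense, and let $\delta>0$. Then there is a thin set $Z$ that meets every continuum in $F$ of diameter at least $\delta$.
\end{proposition}

We use three classical facts.
\begin{itemize}
\item In a connected, locally connected, locally compact separable metric space, two disjoint closed sets are joined by two disjoint arcs, unless a single point lies on all arcs joining them \cite{Wh}.
\item A countable union of totally disconnected compact subsets of $X$ has dimension at most $0$, and so contains no continuum \cite[1.3.1]{En}.
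\item Two disjoint closed subsets of $X$ can be separated by a closed set that avoids a given set of dimension at most $0$ \cite[1.2.11]{En}.
\end{itemize}
We fix a countable base $\mathcal O$ of connected open sets and a countable dense set $\Delta\subset X$.

\begin{lemma}\label{bypass}
Let $J$ be an arc, $O$ an open set meeting $J$, and $F$ a closed nowhere dense set. Then there is an arc in $O$ that meets $J$ exactly in its two endpoints and is not contained in $F$.
\end{lemma}

\begin{proof}
Suppose not. We may assume that $O$ is connected. Choose $b_0\in J$ and $\varrho>0$ with $\overline B(b_0,2\varrho)\subset O$. Cover the sphere of radius $2\varrho$ around $b_0$ by finitely many connected open subsets $V$ of $O\setminus\overline B(b_0,\varrho)$. For each $V$ that misses $J$, fix an arc in $O$ that starts in $V$ and meets $J$ only in its other endpoint $b_V$. Choose a point $b\in J\cap B(b_0,\varrho)$ different from all $b_V$.

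There are arcs $I_i\subset O\setminus(F\cup J)$ that converge to $\{b\}$. Two disjoint arcs in $O$ from $I_i$ to $J$ would, together with a subarc of $I_i$, contain an arc as in the statement. So some point $c_i$ lies on all arcs in $O$ from $I_i$ to $J$. Local connectedness gives $c_i\to b$.

Let $U_i$ be a component of $O\setminus\{c_i\}$ that meets $I_i$. It misses $J$. Since $c_i$ is not a cut point of $X$, the set $U_i$ is not contained in $B(b_0,2\varrho)$. So for large $i$ it meets, and hence contains, one of the sets $V$. The same $V$ occurs for infinitely many $i$. The arc fixed for $V$ contains all the corresponding points $c_i$, and therefore contains $b$. Thus $b=b_V$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{wall}]
Let $O\in\mathcal O$, and let $p,p'\in\Delta\cap O$ be distinct.

\smallskip
\emph{Claim.} There is a continuum $E\subset O$ containing $p$ and $p'$ such that $E\cap F$ is totally disconnected.
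\smallskip

Consider the space of non-empty compact subsets of $O$ with the Hausdorff metric. Let $\mathcal K$ be the closure in this space of the set of arcs from $p$ to $p'$. It is locally compact, and its elements are continua containing $p$ and $p'$. For $\eta>0$, the elements $E$ such that $E\cap F$ contains no continuum of diameter at least $\eta$ form an open subset of $\mathcal K$. By Baire's theorem it suffices to show that this subset is dense.

Divide an arc $J\in\mathcal K$ into small subarcs. Choose small, pairwise disjoint open sets in $O$, one for each subarc, each of which meets $J$ in a non-empty subset of its subarc. In each of these sets, reroute $J$ by Lemma~\ref{bypass}. The result is an arc close to $J$. It consists of small consecutive pieces, none of which is contained in $F$. So all its subarcs in $F$ are small, and the Claim follows.

\smallskip
Choose such a continuum $E$ for each triple $(O,p,p')$. The union $T$ of the sets $E\cap F$ has dimension at most $0$. Cover $X$ by finitely many closed balls of radius $\delta/8$. Separate each of them from the complement of the concentric open ball of radius $\delta/4$ by a closed set that avoids $T$. Let $Z$ be the intersection of $F$ with the union of these separating sets.

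Then $Z$ is closed and nowhere dense, and meets every continuum in $F$ of diameter at least $\delta$. It misses all the chosen continua $E$. Let $O'$ be a connected open set. Every point of $O'\setminus Z$ can be joined in $O'\setminus Z$ to a point of $\Delta$. Any two points of $\Delta\cap O'$ can be joined by finitely many of the chosen continua lying in $O'$. So $Z$ is thin.
\end{proof}

Two distinct points $a,b$ form a \emph{cut pair} if $X\setminus\{a,b\}$ is disconnected. Both are then local cut points. The following facts are part of Bowditch's theory \cite{Bow98}, but there are short direct proofs.

\begin{lemma}\label{cut}
\mbox{}
\begin{enumerate}
\item There is no continuum consisting of local cut points.
\item The cut pairs form a closed subset of the space of pairs of distinct points.
\item Let $r$ be a ray to a local cut point, and suppose that $t_i\to\infty$ and that the geodesics $r(t_i)^{-1}r(t_i+\cdot)$ converge to a line. Then the endpoints of this line form a cut pair.
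\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $O\in\mathcal O$ and distinct $p,p'\in\Delta\cap O$, take the intersection of all arcs in $O$ from $p$ to $p'$. This is a compact subset of an arc, and it contains no subarc by Lemma~\ref{bypass}. Every local cut point belongs to one of these countably many totally disconnected compact sets.

For the other two statements, let $a,b$ be distinct points that do not form a cut pair. Choose open neighborhoods $V_a,V_b$ with disjoint closures. The compact set $X\setminus(V_a\cup V_b)$ lies in a compact connected subset $H$ of $X\setminus\{a,b\}$.

(ii) Let $a'\in V_a\setminus H$ and $b'\in V_b\setminus H$. A component of $X\setminus\{a',b'\}$ that misses $H$ lies in $V_a$ or in $V_b$. It would then have only one boundary point, which would be a cut point. So $a',b'$ do not form a cut pair.

(iii) Suppose the line runs from $a$ to $b$, where $a,b$ are as above. Let $r$ end at $b_0$, and put $g_i=r(t_i)^{-1}$. Then $g_ib_0\to b$, and $g_i\to a$ uniformly on compact subsets of $X\setminus\{b_0\}$. There is a connected open set $O\ni b_0$ such that $O\setminus\{b_0\}$ is the disjoint union of non-empty open sets $O_1$ and $O_2$.

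For large $i$ we have $H\subset g_i(O_1\cup O_2)$. Each of the connected sets $g_i(O_1\cup\{b_0\})$ and $g_i(O_2\cup\{b_0\})$ meets both $V_a$ and $V_b$, and hence meets $H$. This contradicts the connectedness of $H$.
\end{proof}

\section{A continuum in general position}\label{s:gen}

For a $G$-invariant family $\cR$ of geodesics, let $\cR[A]$ be the language of all segments that lie in the closed $A$-neighborhood of a member of $\cR$. Note that it is invariant under reversal of segments. For $\Gamma\subset X$ let $\cR_\Gamma$ be the family of all translates of rays to points of $\Gamma$. In this section we prove the key statement of the paper.

\begin{proposition}\label{generic}
Let $\cF$ be a language such that $\Lambda(\cF)$ is nowhere dense, and let $A\ge0$. Then there is a continuum $\Gamma\subset X$ such that $\Lambda(\cF\cap\cR_\Gamma[A])$ is totally disconnected.
\end{proposition}

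By \eqref{scale} there is $\delta_0>0$ with the following property. If $E$ is a continuum with $\diam E\ge e^{-\eps n}$, $r$ is a ray to $x\in E$, and $E'=E(x,\frac12e^{-\eps n})$, then
\begin{equation}\label{blow}
\diam\big(r(n)^{-1}E'\big)\ge\delta_0 .
\end{equation}
By \eqref{fellow}, all rays to points of $E'$ are within distance $D$ of $r(n)$ at time $n$.

\begin{lemma}\label{zoom}
Let $\cF,\cL$ be languages such that $\Lambda(\cF\cap\cL)$ is totally disconnected. Then there is $\ell\in\N$, with $e^{-\eps\ell}\le1/2$, such that the following holds. If $E\subset\Lambda(\cF)$ is a continuum and $\diam E\ge e^{-\eps n}$, then some ray $r$ to a point of $E$ satisfies $r[n,n+\ell]\notin\cL$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(E,n)$ for all large $\ell$. For each of them form the continuum in \eqref{blow}. Each of its points has the form $wy$, where $|w|\le D$ and $y$ is the endpoint of a ray whose initial segment of length $\ell$ lies in $\cF\cap\cL$. A Hausdorff limit as $\ell\to\infty$ is a continuum in $\bigcup_{|w|\le D}w\Lambda(\cF\cap\cL)$. This is impossible.
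\end{proof}

\begin{lemma}\label{past}
There is a compact set $Q\subset X$ that contains no local cut points and has the following property. Every continuum contains the endpoint of a ray $r$ such that all limit points of the sequence $r(t)^{-1}$ lie in $Q$.
\end{lemma}

\begin{proof}
Let $\cC$ be the family of lines whose endpoints form a cut pair. By Lemma~\ref{cut}(ii) and compactness, a $\cC[D]$-ray stays within distance $D$ of a single line in $\cC$. So it ends at a local cut point, and $\Lambda(\cC[D])$ is totally disconnected by Lemma~\ref{cut}(i). Let $\ell$ be given by Lemma~\ref{zoom} for $\cL=\cC[D]$ and the language $\cF$ of all segments.

Let $\mathcal N$ be the language of segments that have no subsegment of length $2\ell$ in $\cC[0]$, and put $Q=\Lambda(\mathcal N)$. By Lemma~\ref{cut}(iii), $Q$ contains no local cut points.

Let $E_0$ be a continuum with $\diam E_0\ge e^{-\eps n_0}$, and put $n_i=n_0+i\ell$. Suppose $E_i$ has been defined and $\diam E_i\ge e^{-\eps n_i}$. Choose a ray to a point $x_i\in E_i$ whose segment between the times $n_i$ and $n_{i+1}$ is not in $\cC[D]$. Put $E_{i+1}=E_i(x_i,e^{-\eps n_{i+1}})$.

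Let $r$ be a ray to the point of $\bigcap_iE_i$. By \eqref{fellow}, $r[n_i,n_{i+1}]\notin\cC[0]$ for all $i$. So all segments of $r$ after time $n_0$ belong to $\mathcal N$, and so do their reversals. The segments $r(t)^{-1}r(t-\cdot)$ run from $1$ to $r(t)^{-1}$, and their subsequential limits are $\mathcal N$-rays. The statement follows.
\end{proof}

The next lemma produces a continuum that avoids prescribed obstacles at a sparse sequence of scales. The point is that the margin $\kappa$ is chosen before the sets $P(g)$.

\begin{lemma}\label{avoid}
Let $Z$ be a thin set, $m\in\N$, and $A\ge0$. There are $\kappa>0$ and $N\in\N$ with the following property. Given sets $P(g)\subset Q$ with $\#P(g)\le m$ for $g\in G$, there is a continuum $\Gamma$ such that
\[
\dist\big(g^{-1}x,\,Z\cup P(g)\big)\ge\kappa
\]
whenever $r$ is a ray to $x\in\Gamma$, $j\ge1$, and $d(g,r(jN))\le A$.
\end{lemma}

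\begin{proof}
For $h\in G$ and $B\in\{A+2D,A+3D\}$ put
\[
T(h,B)=\bigcup_{d(g,h)\le B}g\big(Z\cup P(g)\big).
\]
The set $h^{-1}T(h,B)$ is the union of $\bigcup_{|w|\le B}wZ$ and a bounded number of points of $\bigcup_{|w|\le B}wQ$. All sets of this form are thin. They form a family $\cT$ that is compact in the Hausdorff topology and does not depend on the choice of the sets $P(g)$. It has two uniform properties.
\begin{enumerate}[label=(\alph*)]
\item For every $\delta>0$ there is $\eta_1>0$ such that, for $T\in\cT$, every ball of radius $\delta$ contains a point at distance at least $\eta_1$ from $T$.
\item For every $\delta>0$ there is $\delta'>0$, and then for every $\eta_1>0$ there is $\eta_2>0$, such that the following holds for $T\in\cT$. Any two points $p,p'$ with $\sigma(p,p')\le\delta'$ and distance at least $\eta_1$ from $T$ lie in a compact connected subset of $B(p,\delta)$ at distance at least $\eta_2$ from $T$.
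\end{enumerate}
Property (a) follows from compactness, since thin sets are nowhere dense. For (b), choose $\delta'$ so that any two points at distance at most $\delta'$ lie in a connected open set of diameter less than $\delta/2$. A sequence of counterexamples with $\eta_2\to0$ would have a limit $(T,p,p')$. The points $p,p'$ are joined, within such an open set, by an arc that misses $T$. Adding small connected neighborhoods of $p$ and $p'$ gives a contradiction.

Let $n\in\N$ and $\varrho=e^{-\eps n}$. Call $x$ \emph{$(n,\eta)$-safe} if it has distance at least $\eta\varrho$ from $g(Z\cup P(g))$ whenever $r$ is a ray to $x$ and $d(g,r(n))\le A+D$.

\smallskip
\emph{Claim.} There is $\eta\in(0,1)$, independent of $n$ and the sets $P(g)$, such that every compact connected set $E$ is within Hausdorff distance $\varrho$ of a compact connected set of $(n,\eta)$-safe points.
\smallskip

Let $c>0$ be a small constant. Choose a finite sequence of points $y_i\in E$ that is $c\varrho$-dense in $E$ and satisfies $\sigma(y_i,y_{i+1})\le c\varrho$. Let $h_i$ be the $n$-th vertex of a ray to $y_i$. Then $d(h_i,h_{i+1})\le D$.

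Apply (a) near $h_i^{-1}y_i$ and use \eqref{dist}. We obtain a point $p_i\in B(y_i,c\varrho)$ at distance $\gtrsim\varrho$ from $T(h_i,A+3D)$. Both $p_i$ and $p_{i+1}$ then have distance $\gtrsim\varrho$ from $T(h_i,A+2D)$.

Now apply (b) to $h_i^{-1}p_i$ and $h_i^{-1}p_{i+1}$. Here $\delta$ is fixed so small that $h_i$ maps $B(h_i^{-1}p_i,\delta)$ into $B(y_i,\varrho)$, and $c$ so small that the two points are $\delta'$-close. We obtain a compact connected subset of $B(y_i,\varrho)$ that contains $p_i$ and $p_{i+1}$ and has distance $\gtrsim\varrho$ from $T(h_i,A+2D)$. By \eqref{fellow} its points are $(n,\eta)$-safe for a uniform $\eta$. The union of these sets proves the Claim.

\smallskip
Put $\varrho_j=e^{-\eps jN}$. Choose $N$ so large that
\[
\sum_{i>j}\varrho_i\le\tfrac12\eta\varrho_j\ \text{ for all }j,\qquad\sum_{j\ge1}\varrho_j<\tfrac14\diam X .
\]
Start with $\Gamma_0=X$. By the Claim, choose $\Gamma_j$ within Hausdorff distance $\varrho_j$ of $\Gamma_{j-1}$, consisting of $(jN,\eta)$-safe points. These sets converge to a continuum $\Gamma$.

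Every $x\in\Gamma$ is within $\frac12\eta\varrho_j$ of $\Gamma_j$. If $g$ is as in the statement, then \eqref{fellow} shows that $x$ has distance at least $\frac12\eta\varrho_j$ from $g(Z\cup P(g))$. The lemma now follows from \eqref{dist}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{generic}]
Let $\beta$ be a segment, indexed by $[0,n]$, in the $A$-neighborhood of a ray $r'$. Assigning to $t$ a time at which $r'$ is nearest to $\beta(t)$ changes distances by at most $2A$. So there are an integer $k$ and a sign such that $k\pm t\ge0$ and $d(\beta(t),r'(k\pm t))\le A_1$ for $0\le t\le n$. Here $A_1$ depends only on $A$.

\smallskip
\emph{The choice of $\Gamma$.} The set $F=\bigcup_{|w|\le D}w\Lambda(\cF)$ is closed and nowhere dense. By Proposition~\ref{wall} there is a thin set $Z$ that meets every continuum in $F$ of diameter at least $\delta_0$. Choose points $p_1,\dots,p_m$ that are $\delta_0/8$-dense in $X$. Extend each function $\sigma(p_l,\cdot)$ to a continuous function $f_l$ on $\overline G$. Let $\kappa$ and $N$ be given by Lemma~\ref{avoid} for $Z$, $m$, and $A_1+D$.

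Choose finitely many points $b_i\in Q$ that are $\kappa/2$-dense in $Q$. Choose equally many pairwise disjoint, non-empty open intervals $V_i\subset(\delta_0/8,\delta_0/4)$. Put
\[
O_i=\bigcup_{l=1}^mf_l^{-1}(V_i)\subset\overline G,\qquad P(g)=\{b_i:g^{-1}\in O_i\}.
\]
Each point lies in at most $m$ of the open sets $O_i$, and so $\#P(g)\le m$. By the intermediate value theorem, every continuum of diameter at least $\delta_0$ meets every $O_i$. Let $\Gamma$ be given by Lemma~\ref{avoid} for these sets $P(g)$.

\smallskip
\emph{Sorting the rays.} Fix a sign and a residue class $c$ modulo $N$. Let $\Lambda_{\pm,c}$ be the set of endpoints of the $\cF$-rays $r$ with the following property. For every $n$ there are $g_n\in G$, a ray $r_n$ to a point $x_n\in\Gamma$, and an integer $k_n\equiv c$ such that
\begin{equation}\label{track}
k_n\pm t\ge0,\qquad d\big(g_nr(t),r_n(k_n\pm t)\big)\le A_1\qquad\text{for }0\le t\le n .
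\end{equation}
The condition for $n$ depends only on $r[0,n]$, and it implies the condition for all smaller $n$. So the finitely many sets $\Lambda_{\pm,c}$ are compact, and they cover $\Lambda(\cF\cap\cR_\Gamma[A])$. It suffices to show that none of them contains a continuum.

Suppose $E\subset\Lambda_{\pm,c}$ is a continuum. Let $r_0$ be a ray to a point $\xi_0\in E$ as in Lemma~\ref{past}. Take a large $t$ with $c\pm t\equiv0$ modulo $N$, and put
\[
h=r_0(t),\qquad E'=E(\xi_0,\tfrac12e^{-\eps t}).
\]
By \eqref{shift} and \eqref{blow}, $h^{-1}E'$ is a continuum in $F$ of diameter at least $\delta_0$.

Let $\xi\in E'$, and let $r,g_n,r_n,x_n,k_n$ be as in \eqref{track} for $\xi$. Then $d(h,r(t))\le D$. For $n>t$ the number $k_n\pm t$ is a positive multiple of $N$, and $g_nh$ is within $A_1+D$ of $r_n(k_n\pm t)$. Hence
\begin{equation}\label{away}
\dist\big(h^{-1}g_n^{-1}x_n,\,Z\cup P(g_nh)\big)\ge\kappa .
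\end{equation}

\smallskip
\emph{Case 1: the sign is $+$.} The geodesic $g_n^{-1}r_n$ passes near $1$, then near $r(n)$, and ends at $g_n^{-1}x_n$. So $g_n^{-1}x_n\to\xi$, and \eqref{away} gives $h^{-1}\xi\notin Z$. Thus $h^{-1}E'$ misses $Z$, contrary to the choice of $Z$.

\smallskip
\emph{Case 2: the sign is $-$.} Now $g_n^{-1}r_n$ starts at $g_n^{-1}$. It passes near $r(n)$, then near $h$, then near $1$, and ends at $g_n^{-1}x_n$. Therefore
\[
g_n^{-1}\to\xi\ \text{ in }\overline G,\qquad\big(h^{-1}g_n^{-1}x_n\,\big|\,h^{-1}\big)\ge t-O(1),
\]
where the constant is independent of $t$, $\xi$, and $n$. By the choice of $r_0$, the element $h^{-1}$ approaches $Q$ as $t\to\infty$. So if $t$ is large enough, there is one point $b\in Q$ such that
\[
\sigma(h^{-1}g_n^{-1}x_n,b)<\kappa/2\qquad\text{for all }\xi\in E'\text{ and }n>t .
\]
Choose $i$ with $\sigma(b,b_i)\le\kappa/2$, and then $\xi\in E'$ with $h^{-1}\xi\in O_i$. Since $(g_nh)^{-1}\to h^{-1}\xi$, we have $b_i\in P(g_nh)$ for large $n$. This contradicts \eqref{away}.
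\end{proof}

\section{Construction of the word metric}\label{s:metric}

We first construct a length function to which Proposition~\ref{criterion} applies with room to spare. Then we approximate it by a word metric.

\begin{proposition}\label{length}
Suppose that $X$ is not a circle. Let $0<a<\eps$, and let $\cF$ be a language such that $\Lambda(\cF)$ is nowhere dense. Then there are a length function $\psi$ and constants $C$ and $\vartheta>1$ such that $s(\psi)=1$, $\psi\ge ad-C$, and $\dim_\psi E\ge\vartheta$ for every continuum $E\subset\Lambda(\cF)$.
\end{proposition}

\begin{proof}
We write $|\beta|$ for the length of an edge path $\beta$ in the Cayley graph. Consider the paths in which every subpath of length $n$ has endpoints at distance at least $(n-6)/2$. By the Morse lemma, there is $A_0$ such that these paths are within Hausdorff distance $A_0$ of every segment with the same endpoints.

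Let $\Gamma$ be given by Proposition~\ref{generic} for $\cF$ and $A=A_0+D$. Let $\ell$ be given by Lemma~\ref{zoom} for $\cF$ and $\cL=\cR_\Gamma[A_0+D]$. Since $a<\eps$, we can choose an integer $R\ge\max\{2,\ell\}$ with
\[
\vartheta=\frac{\eps(R-\ell)-\log4}{aR}>1 .
\]

\smallskip
\emph{The counting function.} A segment of length $\ell$ is \emph{marked} if it does not belong to $\cR_\Gamma[A_0]$. Let $\nu(\beta)$ be the largest number of marked subsegments of $\beta$ whose starting times differ pairwise by at least $R$. Define
\[
\varphi(g,h)=\max_\beta\big(\nu(\beta)-|\beta|+d(g,h)\big),
\]
where $\beta$ runs over all edge paths from $g$ to $h$. Since $\nu(\beta)\le|\beta|/R+1$, the maximum exists and
\begin{equation}\label{count}
0\le\varphi\le d/R+1 .
\end{equation}
The function $\varphi$ is left-invariant. It is symmetric, because reversals of marked segments are marked.

Let $\beta$ be a maximizing path. Replacing a subpath of length $n$ by a geodesic lowers $\nu$ by at most $n/R+3$. So it cannot shorten the path by more than $n/2+3$. Hence $\beta$ is within Hausdorff distance $A_0$ of every segment with the same endpoints.

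Under concatenation of two paths, $\nu$ is additive up to an error of $1$. Concatenating maximizing paths gives one of the two inequalities in the rough additivity of $\varphi$ along geodesics. Splitting a maximizing path at a vertex near the intermediate point gives the other. So for every $\theta\ge a$,
\[
\psi_\theta=\theta d-(\theta-a)R\varphi
\]
is a length function. By \eqref{count} it satisfies $ad-(\theta-a)R\le\psi_\theta\le\theta d$.

\smallskip
\emph{The choice of $\theta$.} By \eqref{count} we have
\[
\psi_\theta\le\big(1+|\theta-\theta'|/a\big)\psi_{\theta'}+C
\]
with $C=C(\theta,\theta')$. So $s(\psi_\theta)$ depends continuously on $\theta$ by Lemma~\ref{crit}(i). Moreover, $s(\psi_a)=s(ad)\ge\eps/a>1$.

If $r$ is a ray to a point of $\Gamma$, then a maximizing path from $1$ to $r(n)$ lies in the $A_0$-neighborhood of $r$. It has no marked subsegments, and so $\psi_\theta(1,r(n))=\theta n$. By Lemma~\ref{crit}(ii), $s(\psi_\theta)\le v/\theta$. Hence there is $\theta$ with $s(\psi_\theta)=1$. We put $\psi=\psi_\theta$.

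\smallskip
\emph{The dimension bound.} Let $E\subset\Lambda(\cF)$ be a continuum with $\diam E\ge e^{-\eps n_0}$. Put $n_i=n_0+iR$ and $\varrho_i=e^{-\eps n_i}$. We construct generations of subcontinua, starting with $E$, such that those of generation $i$ have diameter at least $\varrho_i$.

Let $E'$ be of generation $i$. By Lemma~\ref{zoom}, some ray to a point $x\in E'$ has its segment between the times $n_i$ and $n_i+\ell$ outside $\cR_\Gamma[A_0+D]$. Put $E''=E'(x,e^{-\eps\ell}\varrho_i)$. By \eqref{fellow}, the corresponding segment of every ray to a point of $E''$ is marked.

The function $\sigma(x,\cdot)$ takes all values in $[0,e^{-\eps\ell}\varrho_i]$ on $E''$. So $E''$ contains $M=\lceil e^{\eps(R-\ell)}/4\rceil$ points $y$ at mutual distance at least $4\varrho_{i+1}$. The continua $E''(y,\varrho_{i+1})$ are the children of $E'$.

Choose one point in each continuum of generation $i$. These $M^i$ points have mutual distance at least $\varrho_i$, and so their mutual Gromov products are at most $n_i+O(1)$. A ray $r$ to any of them has marked segments starting at the times $n_0,\dots,n_{i-1}$. Therefore $\varphi(1,r(n_i))\ge i$, and
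\[
\psi(1,r(n_i))\le\theta n_i-(\theta-a)Ri=\theta n_0+aRi .
\]
It follows that the chosen points have mutual $q_\psi$-distance $\gtrsim e^{-aRi}$. Hence $\dim_\psi E\ge(\log M)/(aR)\ge\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{holder}]
It suffices to prove Theorem~\ref{holder}. There is a length function $\psi_Y$ with $\sigma_Y\asymp q_{\psi_Y}$, namely a multiple of the distance between orbit points. For $\lambda>1$, Lemma~\ref{word} gives a word metric $d_S$ with $\psi_Y-C\le Ld_S\le\lambda\psi_Y+C$. By Lemma~\ref{crit}(i), $d_S$ has a visual metric $\sigma$ with parameter $L/\lambda$, and $\sigma\lesssim\sigma_Y^{1/\lambda}$. Since $\lambda$ can be arbitrarily close to $1$, we may assume that $\sigma_Y=\sigma$ is a visual metric for our reference word metric $d$.

If $X$ is a circle, then the nowhere dense sets $F_u$ contain no continua. Proposition~\ref{criterion} applies to $\psi=s(d)d$. It gives a geodesic visual metric $\rho$, and $\rho\lesssim\sigma$ because $s(d)\ge\eps$.

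Now suppose that $X$ is not a circle. Choose $a$ with $\alpha\eps<a<\eps$. Let $k$ be given by Proposition~\ref{criterion} for the constant $\alpha\eps$. The language $\cF=\bigcup_{u\in\cU_k}\cF_u$ satisfies $\Lambda(\cF)=\bigcup_uF_u$, and this set is nowhere dense. Let $\psi$ and $\vartheta$ be given by Proposition~\ref{length}, and fix $\lambda$ with
\[
1<\lambda<\min\{\vartheta,a/(\alpha\eps)\}.
\]

Lemma~\ref{word} gives a word metric $d_S$ with $\psi-C\le Ld_S\le\lambda\psi+C$. By Lemma~\ref{crit}(i), $1/\lambda\le s(Ld_S)\le1$. So the multiple $\psi'=s(Ld_S)Ld_S$ of $d_S$ satisfies
\[
s(\psi')=1,\qquad\lambda^{-1}\psi-C\le\psi'\le\lambda\psi+C .
\]
The lower bound gives $\psi'\ge\alpha\eps d-C'$. The upper bound gives $q_{\psi'}\gtrsim q_\psi^\lambda$. Hence $\dim_{\psi'}E\ge\vartheta/\lambda>1$ for every continuum $E\subset F_u$ with $u\in\cU_k$.

By Proposition~\ref{criterion}, $q_{\psi'}$ is comparable to a geodesic metric $\rho$. This is a visual metric for $d_S$, and $\rho\lesssim q_{\alpha\eps d}\asymp\sigma^\alpha$.
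\end{proof}

\begin{proof}[Proof of Corollary~\ref{rank}]
We use the usual cone construction (compare \cite{BS}). Let $\rho$ be a geodesic visual metric for $d_S$, and now let $\eps$ denote its parameter. After a translation, $\omega$ passes through $1$. Its endpoints are then joined by a $\rho$-geodesic $\gamma\colon[0,\pi]\to X$ of constant speed $\asymp1$. Choose a $d_S$-ray $r_\phi$ to each point $\gamma(\phi)$.

In the disk model of $\mathbb H^2$, the rays from $0$ to the points $e^{i\phi}$ with $0\le\phi\le\pi$ fill a half-plane. Let $f$ send the point at distance $t$ from $0$ on such a ray to $r_\phi(\lfloor t/\eps\rfloor)$.

In both $\mathbb H^2$ and $(G,\eps d_S)$, the Gromov product of the endpoints of the rays with indices $\phi$ and $\phi'$ is $-\log|\phi-\phi'|+O(1)$. So in both spaces, the points at distances $t$ and $t'$ along these rays are at distance
\[
t+t'-2\min\{t,t',-\log|\phi-\phi'|\}+O(1)
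\]
from each other. The boundary line is mapped onto $r_0\cup r_\pi$, which is at bounded Hausdorff distance from $\omega$.
\end{proof}

\section{Remarks and open problems}\label{s:rem}

The last step in the proof of Theorem~\ref{holder} works for every length function that is sufficiently close to $\psi$ in the multiplicative sense. So the metric structures with a geodesic visual metric contain a non-empty open subset of the space of metric structures studied in \cite{OR}. It would be interesting to describe this set for a given group.

Our generating set comes from several compactness arguments, and we have no bound for its size. One can ask whether it can be computed from a presentation. Proposition~\ref{criterion} also gives a condition under which the critical parameter is attained. We do not know whether it is attained for every word metric on every one-ended hyperbolic group.

The proof uses local connectedness, the absence of cut points, and the expanding dynamics on the boundary. It is natural to look for similar statements for relatively hyperbolic groups, and for expanding branched coverings of locally connected continua.

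\end{document}
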